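\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\dd}{{\rm d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\title{Nonnegative Scalar Curvature and the Topology of Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(M,g^{TM})$ be a noncompact complete Riemannian manifold of dimension
$3\leq n\leq 7$ whose scalar curvature is nonnegative near infinity. We show that
$M$ is exhausted by compact domains whose boundaries have almost nonnegative Yamabe
constant. Nothing is assumed about volume, curvature bounds or rates of decay. For
$n=3$ it follows that open handlebodies of genus at least two carry no such metric,
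which answers a question of Gromov, and that ${\bf R}^3$ is the only contractible
$3$-manifold with a complete metric of nonnegative scalar curvature. For $n=4$ we
obtain contractible manifolds carrying no such metric. The proof deforms the
Laplacian and the area functional by two coupled zeroth order terms.
\end{abstract}

\section{Introduction}\label{s0}

Since the work of Schoen--Yau \cite{SY79} and Gromov--Lawson \cite{GL83}, minimal
hypersurfaces and Dirac operators have provided strong restrictions on complete
manifolds of \emph{uniformly} positive scalar curvature. A basic one, obtained from
Gromov's $\mu$-bubbles (cf.~\cite{Gr19,CL24}), is that such a manifold of dimension
$3\le n\leq 7$ is exhausted by compact domains whose boundaries admit metrics of
positive scalar curvature. For the resulting restrictions on contractible manifolds
of dimension four, see \cite{CMM24}.

Much less is understood when the scalar curvature $k^{TM}$ is only positive, or
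nonnegative. Two test cases of Yau's problem \cite{Y82} of classifying
$3$-manifolds of positive scalar curvature are the following.
\begin{itemize}
\item[(a)] Is a complete contractible $3$-manifold with $k^{TM}\geq 0$ diffeomorphic
to ${\bf R}^3$? (cf.~\cite{W24})
\item[(b)] Can the interior of a handlebody of genus at least two carry a complete
metric with $k^{TM}\geq 0$? (Gromov, cf.~\cite{Gr19,CLX25})
\end{itemize}
Chang--Weinberger--Yu \cite{CWY10} answered (a) under uniform positivity, and Wang
\cite{W24} answered it for increasing unions of solid tori. The case where
$k^{TM}>0$ has a suitable quadratic lower bound is treated in \cite{BGS24}. The work
closest to ours is that of Chodosh--Lai--Xu \cite{CLX25}, who answered (a) and (b)
under a bounded geometry hypothesis, using inverse mean curvature flow to find an
exhaustion by spheres and tori. In higher dimensions, Lott \cite{Lo24} gave
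obstructions to nonuniformly positive scalar curvature, notably for metrics of
finite volume.

In this note we prove an exhaustion theorem in all dimensions $3\leq n\leq 7$,
assuming only that $k^{TM}\geq 0$ outside a compact subset. It settles (a) and (b),
and it shows that hyperbolic $3$-manifolds do not occur as cross sections of ends
when $n=4$. We know of no earlier result of this generality. Since the three
dimensional case is being studied very actively, we make no claim of priority for
the consequences in that dimension.

The method has a parallel in Zhang \cite{Z20}. To treat a metric with no positivity near
infinity, he adds to a Dirac operator a small zeroth order term. This makes the
operator invertible near infinity, and the errors it causes are absorbed elsewhere.
Potentials of Dirac operators correspond to prescribed mean curvatures of
$\mu$-bubbles (cf.~\cite{CZ24}), and we work on the hypersurface side, so
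that no spinors are needed. A small term added to the area functional keeps
minimizers from escaping to infinity, as in Zhu \cite{Zhu23}. It causes an error of
size $L^{-2}$ on a hypersurface whose volume is a priori uncontrolled. We therefore
also deform the Laplacian by a potential (cf.~\eqref{eq:u}), and use a solution of
the deformed equation as a weight for the area. The new point is to couple the weight
to the prescribed mean curvature. The error is then confined to a set of volume
$O(L^{2-1/n})$, so that its integral tends to zero.

\section{The main results and their proofs}\label{s1}

The results are stated in Section~\ref{s1.1}. Section~\ref{s1.2} contains the proof
of the exhaustion theorem, and Sections~\ref{s1.3} and~\ref{s1.4} derive its
topological consequences.

\subsection{The main results}\label{s1.1}

Throughout, $(M,g^{TM})$ is a connected noncompact complete Riemannian manifold
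without boundary, of dimension $3\leq n\leq 7$, such that
\begin{gather}\label{eq:hyp}
k^{TM}\geq 0\qquad\text{outside a compact subset of } M.
\end{gather}
A \emph{domain} is a compact smooth $n$-dimensional submanifold with boundary, not
necessarily connected. For a hypersurface $Y\subset M$, we denote by $k^{TY}$ the
scalar curvature of the induced metric. All integrals are taken with respect to the
Riemannian measures.

\begin{thm}\label{t1}
For every compact subset $K\subset M$ and every $\varepsilon>0$, there are a domain
$\Omega$ containing $K$ in its interior and a continuous function $V\geq 0$ on
$Y=\partial\Omega$ such that
\begin{gather}\label{eq:small}
\max_Y V\leq\varepsilon,\qquad \int_YV\leq\varepsilon,
\end{gather}
and such that for all $\psi\in C^\infty(Y)$,
\begin{gather}\label{eq:spec}
\int_Y\Big(\frac83|\dd\psi|^2+\big(k^{TY}+V\big)\psi^2\Big)\geq 0.
\end{gather}
\end{thm}

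In dimension three this has the following consequences.

\begin{thm}\label{t2}
Let $n=3$ and let $M$ be orientable.
\begin{itemize}
\item[\rm(i)] Every compact subset of $M$ lies in the interior of a domain bounded by
spheres and tori.
\item[\rm(ii)] If $M$ is the interior of a compact manifold $\overline M$, then every
component of $\partial\overline M$ is a sphere or a torus. In particular, $M$ is not
the interior of a handlebody of genus at least two.
\item[\rm(iii)] If $M$ is contractible and $k^{TM}\geq0$ everywhere, then $M$ is
diffeomorphic to ${\bf R}^3$.
\end{itemize}
\end{thm}

For a closed connected Riemannian manifold $Z$ of dimension $m\geq3$, let
\begin{gather*}
\mathcal Y(Z)=\inf_{\psi\neq0}\ \|\psi\|_{L^{2m/(m-2)}}^{-2}
\int_Z\Big(\frac{4(m-1)}{m-2}|\dd\psi|^2+k^{TZ}\psi^2\Big)
\end{gather*}
be its Yamabe constant, and set $\mathcal Y_-(Z)=\max\{-\mathcal Y(Z),0\}$. If $Z$ is
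orientable, $\|Z\|$ denotes its simplicial volume.

\begin{thm}\label{t3}
Let $4\leq n\leq7$.
\begin{itemize}
\item[\rm(i)] For every $\varepsilon>0$, every compact subset of $M$ lies in the
interior of a domain whose boundary components $Y_i$ satisfy
\begin{gather}\label{eq:yam}
\sum_i\mathcal Y_-(Y_i)^{\frac{n-1}2}\leq\varepsilon^{\frac{n-1}2}.
\end{gather}
\item[\rm(ii)] If $n=4$ and $M$ is orientable, then the domain can be chosen so that
no $Y_i$ has a hyperbolic piece in its geometric decomposition. If moreover $M$ is
the interior of a compact manifold $\overline M$, then no component of
$\partial\overline M$ has a hyperbolic piece.
\item[\rm(iii)] There are compact contractible smooth $4$-manifolds whose interiors
carry no complete metric satisfying \eqref{eq:hyp}.
\end{itemize}
\end{thm}

\subsection{Proof of Theorem \ref{t1}}\label{s1.2}

Set
\begin{gather}\label{eq:const}
m=n-1,\qquad \gamma=\frac nm=1+\frac1m,\qquad \delta=\frac1{4n}.
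\end{gather}
On the boundary of a domain, $\nu$ denotes the outward unit normal, $A$ the second
fundamental form and $H=\dv\nu$ the mean curvature. The Laplacian is
$\Delta=\dv\nabla$.

Choose a nonempty domain $\Omega_0$ containing $K$ in its interior, such that
$k^{TM}\geq0$ on $E=M\setminus\operatorname{int}\Omega_0$. Let $H_0$ be the mean
curvature of $\partial\Omega_0$, and put $\Lambda=1+\max|H_0|$. As $M$ is complete,
smoothing one half of the distance to $\Omega_0$ gives a smooth proper function
$\rho\colon E\to[0,\infty)$ with
\begin{gather*}
\rho^{-1}(0)=\partial\Omega_0,\qquad|\dd\rho|\leq1 .
\end{gather*}
The letter $C$ stands for positive constants which may depend on these data, but not
on the parameters $j$ and $L$ introduced below.

We begin with the deformation of the Laplacian. Its effect is an integral bound at
infinity which holds whatever the volume growth of $M$ may be.

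\begin{lem}\label{l1}
There is a smooth function $u\colon E\to(0,1]$ with $u=1$ on $\partial\Omega_0$ such
that, with $p>0$ defined by
\begin{gather}\label{eq:p}
\frac1p=\frac1{\Lambda u^{\gamma}}+\delta\rho,
\end{gather}
one has
\begin{gather}\label{eq:u}
\big({-}\Delta+\delta p^2\big)u=0,\qquad \int_Ep^2u<\infty .
\end{gather}
\end{lem}

\begin{proof}
The equation reads $\Delta u=F(x,u)$, where
\begin{gather*}
F(x,s)=\frac{\delta\Lambda^2s^{1+2\gamma}}{(1+\delta\Lambda\rho(x)s^\gamma)^2},
\qquad 0\leq s\leq1 .
\end{gather*}
The function $F$ is of class $C^1$, it is smooth for $s>0$, and
$0\leq F(x,s)\leq\delta\Lambda^2s$.

Take regular values $R_j\to\infty$ of $\rho$, and let $E_j=\{\rho\leq R_j\}$. Consider
the Dirichlet problem
\begin{gather*}
\Delta u_j=F(x,u_j)\ \text{ on }E_j,\qquad u_j=1\ \text{ on }\partial\Omega_0,
\qquad u_j=0\ \text{ on }\{\rho=R_j\}.
\end{gather*}
The constants $0$ and $1$ are a subsolution and a supersolution. Hence there is a
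solution $u_j\in C^{2,\alpha}(E_j)$ with $0\leq u_j\leq1$. By the interior and
boundary elliptic estimates, a subsequence converges in $C^2$ on compact subsets of
$E$ to a solution $u$ with $0\le u\le1$ and $u=1$ on $\partial\Omega_0$. Every
component of $E$ meets $\partial\Omega_0$, and $\Delta u\leq\delta\Lambda^2u$. So $u>0$
by the strong maximum principle, and $u$ is therefore smooth.

The outward normal derivative of $u_j$ along $\{\rho=R_j\}$ is nonpositive. Thus the
divergence theorem and the boundary estimates give
\begin{gather*}
\int_{E_j}F(x,u_j)\leq\int_{\partial\Omega_0}|\dd u_j|\leq C .
\end{gather*}
Fatou's lemma now yields the integral bound in \eqref{eq:u}.
\end{proof}

We fix $u$ and $p$ from now on, and write $\phi=\log u$. From \eqref{eq:p} and
\eqref{eq:u}, one gets
\begin{gather}
\Delta\phi=\delta p^2-|\dd\phi|^2,\label{eq:phi}\\
\dd p=\gamma tp\,\dd\phi-\delta p^2\,\dd\rho,\qquad\text{where}\quad
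t=\frac p{\Lambda u^\gamma}\in(0,1].\label{eq:dp}
\end{gather}

We next deform the area functional. Let $L>1/\delta$ be a regular value of $\rho$. On
$\{\rho<L\}$ define
\begin{gather}\label{eq:q}
q=\frac1{\delta(L-\rho)},\qquad h=p-q .
\end{gather}
Then
\begin{gather}\label{eq:dq}
q\geq\frac1{\delta L},\qquad \dd q=\delta q^2\,\dd\rho .
\end{gather}
For sets of finite perimeter $\Omega$ with
$\Omega_0\subset\Omega\Subset\Omega_0\cup\{\rho<L\}$, consider the weighted
$\mu$-bubble functional (cf.~\cite{Gr19,CL24})
\begin{gather}\label{eq:A}
\mathcal A(\Omega)=\int_{\partial^*\Omega}u-\int_{\Omega\setminus\Omega_0}hu .
\end{gather}

We check that $\mathcal A$ has a smooth minimizer. As $u\leq1$, one has
$\nu(\phi)\leq0$ on $\partial\Omega_0$, and so
\begin{gather*}
h=\Lambda-\frac1{\delta L}>H_0+\nu(\phi)\qquad\text{on }\partial\Omega_0 .
\end{gather*}
Hence, on a thin collar $U\subset E$ of $\partial\Omega_0$, the outward unit normal
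$X$ of the parallel hypersurfaces satisfies $\dv(uX)<hu$. On a thin collar
$U'=\{L'<\rho<L\}$, the field $X=\nabla\rho/|\nabla\rho|$ satisfies $\dv(uX)>hu$,
because $\dv(uX)/u$ is bounded there while $h\to-\infty$ as $\rho\to L$. By the
divergence theorem,
\begin{align*}
\mathcal A(\Omega\cup U)-\mathcal A(\Omega)&\leq
\int_{U\setminus\Omega}\big(\dv(uX)-hu\big),\\
\mathcal A(\Omega\setminus U')-\mathcal A(\Omega)&\leq
-\int_{U'\cap\Omega}\big(\dv(uX)-hu\big).
\end{align*}
Both right hand sides are nonpositive. Thus there is a minimizing sequence of sets
which contain $U$ and avoid $U'$. By compactness and lower semicontinuity, it has a
limit $\Omega$ which minimizes $\mathcal A$. The boundary $Y$ of $\Omega$ is a compact
subset of $\{0<\rho<L\}$. Since $n\leq7$, the regularity theory for hypersurfaces of
prescribed mean curvature shows that $Y$ is smooth (cf.~\cite{Zhu21,CL24}). So
$\Omega$ is a domain containing $K$ in its interior.

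If $h(x)>0$, then $p(x)>q(x)\geq1/(\delta L)$. Therefore $h\leq\delta Lp^2$ everywhere
on $\{\rho<L\}$. From $\mathcal A(\Omega)\leq\mathcal A(\Omega_0)$ and \eqref{eq:u},
one obtains
\begin{gather}\label{eq:area}
\int_Yu\leq\vol(\partial\Omega_0)+\delta L\int_Ep^2u\leq CL .
\end{gather}

We now use the stability of $Y$. Put $y=\nu(\phi)$. The first variation of
\eqref{eq:A} gives
\begin{gather}\label{eq:first}
H=h-y\qquad\text{on }Y,
\end{gather}
and the second variation gives, for all $f\in C^\infty(Y)$,
\begin{gather}\label{eq:second}
\int_Yu\,|\dd f|^2\geq\int_Yu\Big(|A|^2+\Ric(\nu,\nu)-\nabla^2\phi(\nu,\nu)
+\nu(h)\Big)f^2 .
\end{gather}
By the Gauss equation, together with $k^{TM}\geq0$ and $|A|^2\geq H^2/m$,
\begin{gather}\label{eq:gauss}
|A|^2+\Ric(\nu,\nu)=\frac12\big(k^{TM}-k^{TY}+H^2+|A|^2\big)
\geq-\frac12k^{TY}+\frac\gamma2H^2 .
\end{gather}
Let $\dd_Y$ and $\Delta_Y$ be the differential and the Laplacian on $Y$. From
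$\Delta\phi=\Delta_Y\phi+Hy+\nabla^2\phi(\nu,\nu)$ and \eqref{eq:phi}, one has
\begin{gather}\label{eq:hess}
-\nabla^2\phi(\nu,\nu)=\Delta_Y\phi+|\dd_Y\phi|^2+Hy+y^2-\delta p^2 .
\end{gather}
Take $f=u^{-1/2}\psi$ in \eqref{eq:second}, so that
$u|\dd f|^2=|\dd\psi-\frac12\psi\,\dd_Y\phi|^2$. Inserting \eqref{eq:gauss} and
\eqref{eq:hess}, and integrating the term $\psi^2\Delta_Y\phi$ by parts, we find
\begin{gather*}
\int_Y\Big(|\dd\psi|^2+\psi\langle\dd\psi,\dd_Y\phi\rangle
-\frac34\psi^2|\dd_Y\phi|^2+\frac12k^{TY}\psi^2\Big)\geq\int_YQ\psi^2,
\end{gather*}
where
\begin{gather}\label{eq:Q}
Q=\frac\gamma2H^2+Hy+y^2-\delta p^2+\nu(h).
\end{gather}
As $\psi\langle\dd\psi,\dd_Y\phi\rangle\leq\frac13|\dd\psi|^2
+\frac34\psi^2|\dd_Y\phi|^2$, it follows that
\begin{gather}\label{eq:stab}
\int_Y\Big(\frac83|\dd\psi|^2+k^{TY}\psi^2\Big)\geq2\int_YQ\psi^2 .
\end{gather}

To estimate $Q$, note that \eqref{eq:const} and \eqref{eq:first} give
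\begin{gather*}
\frac\gamma2H^2+Hy+y^2=\frac\gamma2\big(h^2+y^2\big)-\frac1mhy,
\end{gather*}
while \eqref{eq:dp}, \eqref{eq:dq} and $|\dd\rho|\leq1$ give
$\nu(h)\geq\gamma tpy-\delta(p^2+q^2)$. Hence
\begin{gather}\label{eq:Q1}
Q\geq\frac\gamma2\big(h^2+y^2\big)+by-2\delta\big(p^2+q^2\big),\qquad
b=\Big(\gamma t-\frac1m\Big)p+\frac qm .
\end{gather}
Since $0<t\leq1$, one has $|\gamma t-\frac1m|\leq1$, and so $|b|\leq p+q$. Completing
the square in $y$, we get
\begin{align*}
Q&\geq\frac\gamma2(p-q)^2-\frac1{2\gamma}(p+q)^2-2\delta\big(p^2+q^2\big)\\
&=\Big(\frac{\gamma-\gamma^{-1}}2-2\delta\Big)\big(p^2+q^2\big)
-\big(\gamma+\gamma^{-1}\big)pq .
\end{align*}
Here $\frac12(\gamma-\gamma^{-1})=\frac{2n-1}{2mn}>\frac1n=4\delta$ and
$\gamma+\gamma^{-1}<3$. Therefore
\begin{gather}\label{eq:Q2}
Q\geq2\delta\big(p^2+q^2\big)-3pq .
\end{gather}
Define
\begin{gather}\label{eq:V}
V=2\max\big\{3pq-2\delta\big(p^2+q^2\big),\,0\big\}.
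\end{gather}
Then \eqref{eq:spec} follows from \eqref{eq:stab} and \eqref{eq:Q2}.

It remains to prove \eqref{eq:small}. At a point where $V>0$, \eqref{eq:V} shows that
\begin{gather}\label{eq:ratio}
\frac{2\delta}3\,q<p<\frac3{2\delta}\,q .
\end{gather}
By \eqref{eq:p}, \eqref{eq:q} and \eqref{eq:ratio}, at such a point
\begin{gather*}
\delta L=\delta\rho+\delta(L-\rho)\leq\frac1p+\frac1q
\leq\Big(\frac3{2\delta}+1\Big)\frac1q .
\end{gather*}
Thus $q\leq C/L$ and $p\leq C/L$ there, and consequently
\begin{gather}\label{eq:sup}
\max_YV\leq CL^{-2}.
\end{gather}
At the same points, \eqref{eq:p}, \eqref{eq:dq} and \eqref{eq:ratio} give
\begin{gather*}
\Lambda u^\gamma\geq p>\frac{2\delta}3\,q\geq\frac2{3L}.
\end{gather*}
As $1/\gamma=1-1/n$, this means that $1\leq CL^{1-1/n}u$ wherever $V>0$. By
\eqref{eq:area},
\begin{gather}\label{eq:vol}
\vol\big(Y\cap\{V>0\}\big)\leq CL^{1-\frac1n}\int_Yu\leq CL^{2-\frac1n}.
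\end{gather}
From \eqref{eq:sup} and \eqref{eq:vol}, we conclude that
\begin{gather*}
\int_YV\leq CL^{-\frac1n}.
\end{gather*}
By Sard's theorem $L$ can be taken arbitrarily large. This gives \eqref{eq:small},
and Theorem~\ref{t1} is proved.\qed

\begin{rem}
The argument gives no bound on the total volume of $Y$, and none is needed. Where the
weight $u$ is very small, so is $p$, and then $Q\geq0$ by \eqref{eq:Q2}. This is the
reason for making $p$ depend on $u$. The restriction $n\leq7$ is used only for the
smoothness of $Y$.
\end{rem}

\subsection{Proof of Theorem \ref{t2}}\label{s1.3}

Apply Theorem~\ref{t1} with $\varepsilon=1$. Let $Y_i$ be a component of $Y$, and let
$\psi$ be $1$ on $Y_i$ and $0$ on the other components. By \eqref{eq:small},
\eqref{eq:spec} and the Gauss--Bonnet theorem, $4\pi\chi(Y_i)\geq-1$. Hence
$\chi(Y_i)\geq0$. Since $Y_i$ is orientable, (i) follows.

For (ii) we use an observation valid in every dimension. Let $M$ be the interior of a
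compact oriented manifold $\overline M$, let $Z$ be a component of
$\partial\overline M$, and let $Z\times[0,\infty)\subset M$ be a closed collar
neighborhood of the corresponding end. If a domain $\Omega$ contains $Z\times\{0\}$
in its interior, then the components of $\partial\Omega$ lying in the collar form a
cycle homologous in the collar to $Z\times\{0\}$. Consequently,
\begin{gather}\label{eq:deg}
\text{these components project to $Z$ with total degree one.}
\end{gather}
A sphere or a torus admits no map of nonzero degree to a surface of genus at least
two. Thus (ii) follows from (i) and \eqref{eq:deg}.

The deduction of (iii) from (i) follows the strategy of \cite{CLX25}. It relies on
the following theorem of Wang \cite{W24}.
\begin{quote}
Let a contractible $3$-manifold be an increasing union of solid tori
$N_j\subset\operatorname{int}N_{j+1}$, such that $N_j$ is null-homotopic in $N_{j+1}$
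and meets every meridian disk of $N_{j+1}$. Then it has no complete metric of
positive scalar curvature.
\end{quote}
Such a manifold has no complete metric with $k^{TM}\geq0$ either. Indeed, by Kazdan's
deformation theorem \cite{K82} the metric would be Ricci flat, hence flat, and the
manifold would be ${\bf R}^3$, which has positive scalar curvature metrics that are
complete.

Let $M$ be contractible. By the Poincar\'e conjecture, proved by Perelman, every
domain in $M$ bounded by one sphere is a ball. Let $K\subset M$ be compact and
connected. Take a domain as in (i), keep its component containing $K$, and add to it
the relatively compact components of its complement. Since $M$ has one end and
$H_1(M;{\bf Z}_2)=0$, the resulting domain $\Omega$ has connected boundary. This
boundary is a sphere or a torus.

If $\partial\Omega$ is a sphere, then $\Omega$ is a ball. If it is a torus, the loop
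theorem provides a compressing disk, because $M$ is simply connected. When the disk
lies outside $\Omega$, adding a neighborhood of it to $\Omega$ gives a domain bounded
by a sphere, which is a ball. When the disk lies inside $\Omega$, cutting along it
gives a ball, so $\Omega$ is a solid torus. Hence every compact subset of $M$ lies in
the interior of a ball or of a solid torus.

Suppose that some compact subset $K_0$ lies in no ball. Then $M$ is an increasing
union of solid tori $N_j\subset\operatorname{int}N_{j+1}$ containing $K_0$. As $M$ is
contractible, we may pass to a subsequence in which $N_j$ is null-homotopic in
$N_{j+1}$. Moreover $N_j$ meets every meridian disk of $N_{j+1}$, for otherwise $K_0$
would lie in a ball. This contradicts Wang's theorem. So $M$ is an increasing union of
open balls. By \cite{B61} and the uniqueness of smooth structures in dimension three,
$M$ is diffeomorphic to ${\bf R}^3$. This proves Theorem~\ref{t2}.\qed

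\subsection{Proof of Theorem \ref{t3}}\label{s1.4}

Let $m=n-1\geq3$, and take $\Omega$ and $V$ as in Theorem~\ref{t1}. Since
$\frac{4(m-1)}{m-2}>\frac83$, \eqref{eq:spec} and H\"older's inequality give, for every
component $Y_i$ and every $\psi\in C^\infty(Y_i)$,
\begin{gather*}
\int_{Y_i}\Big(\frac{4(m-1)}{m-2}|\dd\psi|^2+k^{TY}\psi^2\Big)
\geq-\int_{Y_i}V\psi^2
\geq-\|V\|_{L^{m/2}(Y_i)}\|\psi\|^2_{L^{2m/(m-2)}} .
\end{gather*}
Thus $\mathcal Y_-(Y_i)\leq\|V\|_{L^{m/2}(Y_i)}$. By \eqref{eq:small},
\begin{gather*}
\sum_i\mathcal Y_-(Y_i)^{\frac m2}\leq\int_YV^{\frac m2}
\leq\varepsilon^{\frac m2-1}\int_YV\leq\varepsilon^{\frac m2},
\end{gather*}
which proves (i).

For a closed connected orientable $3$-manifold $Z$, let $v(Z)$ be the total volume of
the hyperbolic pieces in its geometric decomposition, normalized to have curvature
$-1$. We use three known facts.
\begin{itemize}
\item If $v(Z)>0$, then $\mathcal Y(Z)\leq-6\,v(Z)^{2/3}$ for every metric on $Z$
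(Perelman, cf.~\cite[Section~93]{KL08} and \cite{AIL07}).
\item There is a universal constant $v_0>0$ such that $v(Z)=0$ or $v(Z)\geq v_0$ (the
Margulis lemma).
\item The simplicial volume $\|Z\|$ is a fixed positive multiple of $v(Z)$
(cf.~\cite{Gr82,So81}).
\end{itemize}
Take $\varepsilon<6v_0^{2/3}$ in (i). The first two facts give $v(Y_i)=0$ for all $i$,
and the third gives $\|Y_i\|=0$. If $Z$ is a component of $\partial\overline M$, then
\eqref{eq:deg} implies $\|Z\|\leq\sum_i\|Y_i\|=0$. Hence $v(Z)=0$, and (ii) is proved.

For (iii) we use a construction of Gordon \cite{Go75}. Take a hyperbolic slice knot,
for instance the stevedore knot $6_1$. Remove an open tubular neighborhood of a slice
disk from the $4$-ball, and attach a $2$-handle with framing $-\ell$ along a meridian
of the disk. The resulting compact smooth $4$-manifold $W_\ell$ is acyclic. It is also
simply connected, since the meridian normally generates the fundamental group of the
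disk exterior. So $W_\ell$ is contractible. Its boundary is the $1/\ell$ surgery on the
knot, which is hyperbolic for large $\ell$ by Thurston's hyperbolic Dehn surgery
theorem. By (ii), the interior of $W_\ell$ then carries no complete metric satisfying
\eqref{eq:hyp}. This proves Theorem~\ref{t3}.\qed

\begin{rem}
The recent preprint \cite{OAI26} establishes Gromov's inequality
\begin{gather*}
\int_Z\max\big\{{-}k^{TZ},0\big\}^{m/2}\geq a_m\|Z\|,\qquad a_m>0,
\end{gather*}
for closed oriented Riemannian manifolds of any dimension $m\geq3$. Applied to a
conformal metric of constant scalar curvature, it gives
$a_m\|Z\|\leq\mathcal Y_-(Z)^{m/2}$. Granting this result, \eqref{eq:yam} and
\eqref{eq:deg} extend the last statement of Theorem~\ref{t3}(ii) to $5\leq n\leq7$: if
the interior of a compact oriented manifold $\overline M$ carries a complete metric
satisfying \eqref{eq:hyp}, then $\|\partial\overline M\|=0$. None of the theorems above
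depends on \cite{OAI26}.
\end{rem}

\begin{rem}
The product of a paraboloid with a flat torus is a complete metric of positive scalar
curvature on ${\bf R}^2\times T^{n-2}$. So the tori in Theorem~\ref{t2} do occur, and
the bound on the genus of a handlebody is sharp. We do not assert that every closed
manifold with nonnegative Yamabe invariant is the cross section of an end satisfying
\eqref{eq:hyp}. For example, our results do not decide whether $\Sigma\times{\bf R}^2$
has a complete metric of positive scalar curvature when $\Sigma$ is a closed hyperbolic
surface.
\end{rem}

\end{document}
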